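\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{lm}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\pf}{\noindent{\bf Proof.} }

\begin{document}

\begin{center}
{\large\bf Physical measures of typical discrete Lorenz attractors\\ and other pseudohyperbolic attractors}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\bf Abstract.}
We study attractors of diffeomorphisms that have a strongly contracted bundle and a complementary bundle in which volume is expanded. Discrete Lorenz attractors are the main example. We prove that, in any dimension and for a prevalent $C^\infty$ diffeomorphism, every such attractor carries finitely many physical measures, whose basins cover almost all of the absorbing domain. They are SRB measures, they mix exponentially up to a period, and they are stable under random and non-autonomous perturbations. This establishes the finiteness and stochastic stability conjectured by Palis for this class. We assume no strong unstable bundle, no condition on individual central exponents and no smoothness of the strong stable foliation.

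\section{Introduction}

Discrete Lorenz attractors were found in \cite{GOST} in the three-dimensional H\'enon map
\begin{equation}\label{henon}
\bar x=y,\quad \bar y=z,\quad \bar z=M_1+M_2y+Bx-z^2 .
\end{equation}
Near a fixed point with multipliers $(-1,-1,+1)$, the square of this map is the period map of a weakly forced Shimizu--Morioka system, and that system has a Lorenz attractor \cite{CTZ}. Discrete Lorenz attractors are born at many homoclinic and heteroclinic bifurcations \cite{GMO,GST,GOT,Ov}. In particular, Gonchenko and Ovsyannikov \cite{GO} obtained an infinite cascade of them by unfolding a quadratic homoclinic tangency to a saddle with multipliers $\lambda,-\lambda,\gamma$, where $|\lambda^2\gamma|=1$.

These attractors matter because they are {\em pseudohyperbolic} in the sense of Turaev and Shilnikov \cite{TS98,TS08}: one invariant bundle is strongly contracted, and volume is expanded in a complementary one. Every orbit then has a positive maximal Lyapunov exponent, and this remains true after perturbation, even when homoclinic tangencies are present. However, pseudohyperbolicity does not tell us whether time averages exist, how many statistical regimes there are, or whether correlations decay. Palis \cite{Pa} conjectured that, for a dense set of systems, almost every orbit is described by one of finitely many stochastically stable physical measures. We know of no earlier proof of this for discrete Lorenz attractors. The closest results are the following.

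1) Lorenz attractors of autonomous flows have physical measures \cite{APPV}. The proof uses a cross-section to remove the neutral direction, and this reduction is lost under periodic forcing.

2) For partially hyperbolic diffeomorphisms, finiteness is known under additional assumptions of central contraction or expansion \cite{BV,ABV,COSY}. For general $C^\infty$ maps, Ben Ovadia and Burguet \cite{BB} obtain SRB measures from hypotheses of non-zero exponents.

3) Tsujii \cite{Ts} proved finiteness, with no condition on the central exponent, for generic partially hyperbolic endomorphisms of surfaces. He singled out diffeomorphisms, and especially centres of dimension greater than one, as a further problem. For three-dimensional diffeomorphisms, Bortolotti \cite{Bo} treats a nearly neutral centre, assuming transversality and a Lipschitz stable foliation. Tsujii and Zhang \cite{TZ} treat perturbations of time-one maps of generic volume-preserving three-dimensional Anosov flows, where the foliation need not be Lipschitz. These three works use a strong unstable direction, which a discrete Lorenz attractor with a homoclinic tangency to its saddle does not have.

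In this paper we consider all pseudohyperbolic attractors of diffeomorphisms, in every dimension. We show that typically they have finitely many physical measures, and that these are SRB measures, exponentially mixing up to a period, and stable. Here ``typically'' means with probability one after an arbitrarily $C^\infty$-small random perturbation, which is chosen once and then iterated (prevalence, cf.\ \cite{HSY}).
\medskip

{\bf Remark.} Some maps must be excluded. The product of an Anosov automorphism with the identity of a circle is pseudohyperbolic and has no physical measure; see also \cite{CYZ}. We do not prove that the good set is open or that the measures are hyperbolic. Our results apply to almost all small perturbations of the family (\ref{henon}), and make no claim about that polynomial family itself.
\medskip

The perturbation has independent components at all small scales. If an orbit visits a small cell only once, the perturbation in that cell acts on it as fresh noise and smooths its distribution. Orbits with few such visits are rare, because volume is expanded. Applied to many orbits at once, this gives an inequality of Lasota--Yorke type {\em with a loss of derivatives}. The loss is what allows a H\"older foliation. We then remove it by iterating each frequency for its own length of time.

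Several ingredients have known sources. Absolute continuity is obtained by averaging over perturbations in \cite{Ts} and, with independent errors, in \cite{JPS}. Close returns are the main obstacle in the prevalence argument of \cite{KH}. Integration over stable discs comes from \cite{GL}, and operator renewal equations from \cite{Sa}.

In \S 2 we state the main result, Theorem~\ref{main}, and the inequality behind it, Theorem~\ref{LY}. They are proved in \S 4 and \S 3 respectively.

\section{Statement of the problem and main results}

Let $M\subset\R^{D'}$ be a closed smooth manifold of dimension $D$, with volume $m$. Distances are measured in $\R^{D'}$. (A diffeomorphism such as (\ref{henon}), restricted to a large ball, extends to a sphere.) An open set $U$ is an {\em absorbing domain} of a diffeomorphism $f$ if $f(\overline U)\subset U$. We call $U$ and its attractor $\cA=\bigcap_{n\ge0} f^n(U)$ {\em pseudohyperbolic} if there are a continuous invariant splitting $T_\cA M=E^{ss}\oplus E^{cu}$, with dimensions $b,d\ge1$, and constants $C,\kappa>0$, $0<\sigma<1$, such that for all $y\in\cA$ and $n\ge0$:
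\begin{enumerate}
\item[{\bf A)}] $\|Df^n|E^{ss}_y\|\le C\sigma^n$;
\item[{\bf B)}] $\|Df^n|E^{ss}_y\|\,\|(Df^n|E^{cu}_y)^{-1}\|\le C\sigma^n$;
\item[{\bf C)}] $|\det (Df^n|E^{cu}_y)|\ge C^{-1}e^{\kappa n}$.
\end{enumerate}
These conditions are $C^1$-open. We allow $U=M$ and do not assume transitivity. The {\em basin} of an invariant probability measure $\nu$ is the set of $y$ such that $\frac1n\sum_{t<n}\delta_{f^ty}\to\nu$. The measure is {\em physical} if its basin has positive volume.

We now define the perturbations. For each small $\delta$ fix a smooth partition of unity $\{\phi_{\delta,Q}\}_Q$ on $M$. Its supports, called {\em cells}, have diameter at most $\delta$ and bounded overlap, and
$\|\phi_{\delta,Q}\|_{C^j}\le C_j\delta^{-j}$, $\int\phi_{\delta,Q}\,dm\ge\delta^D/C$. Let $\pi$ be the nearest point projection onto $M$. Given $f_0\in{\rm Diff}^\infty(M)$, put
\begin{equation}\label{pert}
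f_\omega=\pi\circ\Big(f_0+\sum_{n\ge n_*}a_n\sum_Q\phi_{\delta_n,Q}\,\omega_{n,Q}\Big),
\qquad \delta_n=e^{-n^{1/2}},\quad a_n=e^{-n^{3/4}} .
\end{equation}
The $\omega_{n,Q}\in\R^{D'}$ are independent. They have a common $C^\infty$ density, supported in the unit ball and positive at $0$. The variables with a given $n$ form {\em level $n$}. Since $\sum a_n\delta_n^{-j}<\infty$ for every $j$, for large $n_*$ the maps $f_\omega$ form a compact subset of ${\rm Diff}^\infty(M)$. This set shrinks to $f_0$ as $n_*\to\infty$.

\begin{theorem}\label{main}
For every $f_0$ and almost every $\omega$, the following holds for every pseudohyperbolic absorbing domain $U$ of $f=f_\omega$. There are $\tau\ge1$ and finitely many $f^\tau$-invariant probability measures $\nu_i$ on $\cA$, permuted by $f$, with these properties.
\begin{enumerate}
\item[1)] The basins $\cB_i\subset U$ of the $\nu_i$ under $f^\tau$ coincide, up to sets of zero volume, with non-empty open sets, and they cover almost all of $U$. Thus the measures $\bar\nu_i=\frac1\tau\sum_{t<\tau}f^t_*\nu_i$ are all the physical measures of $f$ in $U$.
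\item[2)] There are $C,\gamma>0$ such that, for $u\in C^1_c(U)$, $\varphi,\psi\in C^1(M)$ and $t\ge0$,
\begin{align*}
\Big|\int u\cdot\varphi\circ f^{\tau t}\,dm-\sum_i\nu_i(\varphi)\int_{\cB_i}u\,dm\Big|&\le Ce^{-\gamma t}\|u\|_{C^1}\|\varphi\|_{C^1},\\
|\nu_i(\varphi\cdot\psi\circ f^{\tau t})-\nu_i(\varphi)\nu_i(\psi)|&\le Ce^{-\gamma t}\|\varphi\|_{C^1}\|\psi\|_{C^1}.
\end{align*}
\item[3)] Each $\bar\nu_i$ is an ergodic SRB measure: it has a positive Lyapunov exponent and absolutely continuous conditional measures on unstable manifolds.
\item[4)] For every continuous $\varphi$ and $\eps>0$ there is a $C^2$-neighbourhood of $f$ such that, for any sequence $\tilde f_1,\tilde f_2,\dots$ in it and almost every $y\in U$,
$$
\limsup_{n\to\infty}\frac1n\sum_{t=1}^n\varphi(\tilde f_t\circ\dots\circ\tilde f_1(y))\le\max_i\bar\nu_i(\varphi)+\eps .
$$
\end{enumerate}
If $f|_\cA$ is topologically transitive, the physical measure is unique.
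\end{theorem}

Item 4 contains stochastic stability. Take the $\tilde f_t$ independent and identically distributed. By Fubini's theorem, every absolutely continuous stationary probability measure in $U$ obeys the same bound on the mean of $\varphi$. So all zero-noise limits of such measures lie in the convex hull of the $\bar\nu_i$.

\begin{cor}\label{fam}
The diffeomorphisms all of whose pseudohyperbolic attractors have properties 1)--4) are dense in ${\rm Diff}^r(M)$, $1\le r\le\infty$. Every smooth family $f_\mu$, with $\mu$ in a compact finite-dimensional ball, is $C^\infty$-approximated by families that consist of such diffeomorphisms for almost every $\mu$.
\end{cor}

For example, being a general three-parameter unfolding of the resonant tangency of \cite{GO} is an open condition on a family. Hence, for a dense set of these unfoldings, the discrete Lorenz attractors have properties 1)--4) at almost every parameter value in every domain of the cascade. Theorem~\ref{main} also applies near the time-one map of any Anosov flow.

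To state the main inequality we fix local coordinates. Properties 1)--4) depend only on $\cA$, since an iterate of $f$ takes any absorbing domain of $\cA$ into any other. Given a map with a pseudohyperbolic attractor, choose:
\begin{itemize}
\item an absorbing domain $U$ on which the stable and centre-unstable cone fields are defined;
\item finitely many small charts $(s,x)\in[-4,4]^b\times[-4,4]^d$ in $U$, centred at points of $\cA$, with axes along $E^{ss}$ and $E^{cu}$;
\item a smaller absorbing domain $U_0$, and smooth functions $\chi_i\ge0$, supported in the cube $|s|,|x|\le\frac12$ of the $i$-th chart, with $\sum\chi_i=1$ near $\overline U_0$;
\item a smooth function $0\le\chi\le1$, supported in $U$ and equal to $1$ on all the charts.
\end{itemize}
In charts we use the maximum norm. Let $K_i$ be the cube $|s|,|x|\le1$ and let $K=\bigcup K_i$. The same objects serve for all $f$ in a small open $C^1$-neighbourhood $\cN$ of the given map. We arrange that planes of slope at most $1/10$ over the $s$-space lie in the stable cone, and that $E^{ss}$, which extends invariantly to $U$, has slope less than $1/20$.

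We use the following classical facts \cite{HPS,PS,BP,PSW}, whose proofs involve only forward orbits in $U$. The bundle $E^{ss}$ is uniquely integrable to an invariant foliation with uniformly smooth leaves. In a chart, write the leaf through $(0,\xi)$, $|\xi|\le3/4$, as $x=g_\xi(s)$, and call its part over $|s|\le1$ a {\em plaque}. For some $\alpha>0$, the map $(s,\xi)\mapsto(s,g_\xi(s))$ and its inverse are $\alpha$-H\"older, and $dm=\varrho(s,\xi)\,ds\,d\xi$ with $\varrho$ positive and $\alpha$-H\"older.

Let $Lh=(h/|\det Df|)\circ f^{-1}$ be the transfer operator. Fix a smooth probability density $\beta$ with compact support in $(-1,1)^b$. Define $\Pi=\sum_i\Pi_i$, where $\Pi_ih$ vanishes off the plaques of the $i$-th chart and
\begin{equation}\label{Pi}
\Pi_ih(s,g_\xi(s))=\frac{\beta(s)}{\varrho(s,\xi)}\,G_i(\xi),\qquad
G_i(\xi)=\int(\chi_ih)(s',g_\xi(s'))\,\varrho(s',\xi)\,ds' .
\end{equation}
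For $h$ supported in $U_0$, the operator $\Pi$ just redistributes the mass of $h\,dm$ along plaques.

\begin{theorem}\label{LY}
For almost every $\omega$ such that $f=f_\omega\in\cN$, there are $\theta,c>0$ with the following property. For every $\eps>0$, all $n\ge n(\eps,\omega)$ and all $u\in C^1_c(U)$,
\begin{equation}\label{ly}
\|\Pi L^nu\|_{C^\theta}\le e^{\eps n}\|u\|_{L^1}+e^{-cn}\|u\|_{C^1}.
\end{equation}
\end{theorem}

\section{Proof of Theorem~\ref{LY}}

All maps in this section are of the form $f_\omega$ and lie in $\cN$, and the constants in the lemmas are uniform over them. Fix $\Lambda\ge e^\kappa$ strictly larger than the Lipschitz constants of $f^{\pm1}$. Then the $j$-th derivatives of $f^{\pm t}$ are at most $C_j\Lambda^{jt}$. We write $y_t=f^ty$.

\subsection{Admissible discs}

Fix $r\ge2$, to be chosen in \S\ref{end}. An {\em admissible disc} is a graph $W=\{x=g(s),\ |s|\le3\}$ in some chart $i$ that meets $K_i$ and satisfies $\|Dg\|\le1/10$ and $\|D^jg\|\le R$ for $2\le j\le r$. Put $W^\circ=W\cap K_i$, and let $W'$ be the part of $W$ over $|s|\le2$. For Borel $h\ge0$ let
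$$
\|h\|_*=\sup_W\int_{W^\circ}h,\qquad Z_n=\sup_W\int_{W'}L^n\chi ,
$$
where discs carry their Riemannian volume. On $f^{-n}W$ define the weight
$w_n={\rm Jac}(f^n|f^{-n}W)/|\det Df^n|$. Then $\int_WL^nh=\int_{f^{-n}W}h\,w_n$.

\begin{lm}\label{discs}
There are $R,n_0,C$, depending on $r$, such that the strong stable leaves satisfy the above bounds, $f^{n_0}(\overline U)\subset U_0$, and the following holds for $n\ge n_0$. If $W$ is admissible, $y\in K_i$ and $f^ny\in W'$, then $y$ lies on an admissible disc $V\subset f^{-n}W$ of the $i$-th chart. Two such discs of one chart are equal or disjoint. Moreover,
$$
{\rm diam}\,f^tV\le C\sigma^t\quad(0\le t\le n),\qquad \max_Vw_n\le C\min_Vw_n,\qquad \max_V w_n\le Ce^{-\kappa n}.
$$
\end{lm}

\pf This is the usual graph transform; $\sigma$ and $\kappa$ are adjusted slightly, once and for all, to suit $U$ and $\cN$. Points of the charts have their forward orbits in $U$. By {\bf A} and {\bf B}, the tangent spaces of $f^{-n}W$ at such points are exponentially close to $E^{ss}$, and $f^t$ contracts them by $C\sigma^t$. So the graph through $y$ continues over $|s|\le3$ before its image reaches $\partial W$. The set of $s$ over which two such graphs coincide is open and closed.

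Under a long fixed backward iterate, the derivative of order $j\ge2$ of a graph is multiplied by a factor less than $1/2$, and a term bounded by the lower derivatives is added. By induction on $j$, the derivatives up to order $r$ eventually fall below a constant $R$ independent of their initial bounds. The discs $f^tV$ thus have bounded curvature and exponentially small diameter, which bounds the distortion of $w_n$. Finally, $1/w_n$ is the Jacobian induced on normal spaces. It is comparable to the Jacobian on a $d$-plane in the centre-unstable cone, and {\bf C} applies. $\Box$
\medskip

Let $\cV_n(W)$ be the set of these discs $V$ for which $f^n(V^\circ)$ meets $W^\circ$, and let $w(V)=\max_Vw_n$. The sets $V^\circ$ cover $U_0\cap f^{-n}W^\circ$. For large $n_0$ we have $f^nV\subset W'$, so that
\begin{equation}\label{sumw}
\sum_{V\in\cV_n(W)}w(V)\le C\int_{W'}L^n\chi\le CZ_n .
\end{equation}
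Covering $U_0\cap f^{-n_0}W'$ by a bounded number of sets $V^\circ$ gives, conversely,
\begin{equation}\label{Zstar}
Z_{n+n_0}\le C\|L^n\chi\|_*\qquad(n\ge n_0).
\end{equation}
A {\em tube} is a function $T_{g,\eta}=\eta^{-d}\,{\bf 1}\{(s,x)\in K_i:\ |x-g(s)|\le\eta\}$, where $g$ is admissible and $0<\eta\le1$. Translates of $g$ that meet $K_i$ are admissible. Hence every tube $T$ satisfies
\begin{equation}\label{tube}
\int Th\,dm\le C\|h\|_* .
\end{equation}

\subsection{Orbits with many close returns}

From now on $n$ is large, $\delta=\delta_n$, $\ell=\lfloor n^{1/4}\rfloor$ and $\ell'=\lfloor n^{1/3}\rfloor$. A factor $e^{o(n)}$ may depend on $r$ and on the numbers $p,q$ below, and is uniform in everything else.

Let $O\subset M$ be finite, and consider an orbit segment $y_0,\dots,y_j$. A time $t<j$ is {\em free} (relative to $O$) if $y_t$ is at distance greater than $2\delta$ from $O$ and from all $y_{t'}$ with $t'<j$, $t'\ne t$.

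\begin{lm}\label{count}
Suppose $p>0$, $Z_\ell\le e^{p\ell}$, $\#O\le n^2$ and $j\le n$. Let $E$ be the set of $y\in U$ with at least $N$ non-free times $t<j$. Then
$$
\|L^j{\bf 1}_E\|_*\le e^{o(n)}\,e^{pj-(p+\kappa)N/2}.
$$
\end{lm}

\pf We may assume $N\le j$ and $j>3\ell'$, since otherwise the estimate is trivial. Call $t$ {\em predictable} if $y_t$ is within $4\delta$ of $O$ or of some $y_{t'}$ with $t<t'<j$. A time that is neither free nor predictable has an earlier partner within $2\delta$, and that partner is predictable. Two such times cannot share a partner, because the first of them would then be predictable. So there are at least $N/2$ predictable times.

Choose a residue class mod $\ell$, and let $t_0<\dots<t_J$ be its members in $[n_0,j-2\ell']$. For every $y\in E$, some class has at least $(N/2-3\ell')/\ell$ indices $i<J$ with $t_i$ predictable. There are at most $\ell\,2^{n/\ell}=e^{o(n)}$ choices of the class and of this set $S$ of indices. We fix them, and let $E_S$ be the corresponding part of $E$.

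If $y\in E_S$ and $y_j\in W^\circ$, there is a chain of discs
$$
V_J\in\cV_{j-t_J}(W),\qquad V_i\in\cV_\ell(V_{i+1})\quad(i<J),\qquad y_{t_i}\in V_i^\circ .
$$
Weights are multiplicative, so
\begin{equation}\label{chain}
\int_{W^\circ}L^j{\bf 1}_{E_S}\le\sum_{\rm chains}\ \prod_{i=0}^Jw(V_i)\int_{V_0^\circ}L^{t_0}1 ,
\end{equation}
where only chains arising in this way are counted. The last integral and the sum over $V_J$ are at most $e^{C\ell'}$. Given $V_{i+1}$, the sum over $V_i$ is at most $Ce^{p\ell}$ by (\ref{sumw}). We claim that for $i\in S$ it is at most $Cn^2e^{-\kappa\ell}$. The lemma follows from this claim, because $(Cn^2)^{n/\ell}=e^{o(n)}$.

Let $t=t_i$, $i\in S$, and suppose $|y_t-y_{t'}|\le4\delta$ with $t'>t$. If $t'-t<\ell'$, replace $t'-t$ by its first multiple in $[\ell',2\ell')$. In either case we obtain $t'\in[t+\ell',j]$ with $|y_t-y_{t'}|\le4\ell'\Lambda^{2\ell'}\delta$. The point $y_{t'}$ lies in $f^{t'-t_{i+1}}V_{i+1}$, which has diameter at most $C\sigma^{\ell'-\ell}$. Taking $O$ into account, we see that $y_t$ lies in one of at most $n^2+n$ balls determined by $V_{i+1}$, of radius
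$$
\rho_n=4\ell'\Lambda^{2\ell'}\delta+C\sigma^{\ell'-\ell}=o(\Lambda^{-2\ell}).
$$
Two points of $f^{-\ell}V_{i+1}$ in such a ball have images joined in $V_{i+1}$ by a path of length at most $C\Lambda^\ell\rho_n$. So the points themselves are joined in $f^{-\ell}V_{i+1}$ by a path of length $o(1)$. The ball therefore meets $V_i^\circ$ for at most one disc $V_i$ in each chart. Since $w(V_i)\le Ce^{-\kappa\ell}$, the claim follows. $\Box$

\subsection{Averaging over one level}

Let $\cG_n(p)$ be the set of $\omega$ such that $f_{\omega'}\in\cN$ and $Z_\ell(f_{\omega'})\le e^{p\ell}$ for every $\omega'$ that differs from $\omega$ only at level $n$. This event does not depend on level $n$. In this subsection all other levels are fixed so that $\cG_n(p)$ holds, and $\E$ is the expectation over the variables $\omega_Q=\omega_{n,Q}$.

For $y\in M$ choose measurably a cell $Q(y)$ with $\phi_{\delta,Q(y)}(y)\ge1/C$. Recall that $\pi$ is a submersion and that $a_n^{-1}=e^{o(n)}$. Hence:
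\begin{quote}
$(*)$ if $y$ and all variables except $\omega_{Q(y)}$ are fixed, the point $f(y)$ has a density whose $C^A$-norm is $e^{o(n)}$, for each fixed $A$.
\end{quote}
We write $f_Q$ for the map obtained by setting $\omega_Q=0$. It equals $f$ outside the cell $Q$.

For $0\le k\le n$, let $E_k(O)$ be the set of $y\in U$ whose segment $y_0,\dots,y_n$ has at least $k/2$ non-free times in $[n-k,n)$. Thus $E_0(O)=U$.

\begin{lm}\label{one}
Let $u\ge0$ be supported in $U$, let $T$ be a tube and let $\#O\le n^2-n$. Fix arbitrarily the variables of all cells meeting $O$. Then, averaging over the other variables,
$$
\E\int_{E_k(O)}u\cdot T\circ f^n\,dm\le H_k,
$$
where
$$
H_k=e^{o(n)}e^{(p+\kappa)k/4}\Big(\|u\|_{L^1}\max_{k\le j\le n}e^{(p-\kappa)j/2}+\|u\|_\infty\, e^{(p-\kappa)n/2}\Big).
$$
\end{lm}

\pf Points of $E_k(O)$ with no free time before $n-k$ have at least $n-k/2$ non-free times. By Lemma~\ref{count} and (\ref{tube}), they contribute at most the second term.

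For the other points let $t$ be the last free time before $n-k$, and put $j=n-t-1\ge k$. Fix $y$ and $t$. Let $\Omega_Q$ be the event that $Q(y_t)=Q$ and that the cell $Q$ misses $O\cup\{y_0,\dots,y_{t-1}\}$. These events are disjoint, and one of them occurs if $t$ is free. Neither $\Omega_Q$ nor, on $\Omega_Q$, the points $y_0,\dots,y_t$ depend on $\omega_Q$.

If $t$ is free, the orbit does not return to $Q$ before time $n$. So $y_{t+1},\dots,y_n$ is the $f_Q$-orbit of $z=y_{t+1}$. Hence $z$ belongs to the set $E$ of Lemma~\ref{count}, taken for the map $f_Q$, the set $O\cup\{y_0,\dots,y_t\}$ and $N=j-k/2$. This set $E$ does not depend on $\omega_Q$. By $(*)$, (\ref{tube}) and Lemma~\ref{count}, the average over $\omega_Q$ of ${\bf 1}_E(z)T(f_Q^jz)$ is at most
$$
e^{o(n)}\int_ET\circ f_Q^j\,dm\le e^{o(n)}e^{(p-\kappa)j/2+(p+\kappa)k/4}.
$$
It remains to sum over the disjoint events $\Omega_Q$ and over $t$, and to integrate against $u$. $\Box$
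\medskip

Now take a fixed number $q$ of initial points $y^1,\dots,y^q$, and put $O_i=\{y^{i'}_t:\ i'<i,\ t<n\}$. For any $k_1,\dots,k_q$ we have
\begin{equation}\label{many}
\E\int\prod_{i=1}^q u(y^i)\,T(y^i_n)\,{\bf 1}_{E_{k_i}(O_i)}(y^i)\,dm(y^1)\cdots dm(y^q)\le\prod_{i=1}^qH_{k_i}.
\end{equation}
Indeed, fix $y^1,\dots,y^{q-1}$ and compute their orbits step by step, revealing $\omega_Q$ when an orbit enters $Q$. This reveals exactly the cells meeting $O_q$, and it determines the first $q-1$ factors. The remaining variables keep their original law. So Lemma~\ref{one} bounds the conditional expectation of the integral over $y^q$, and we continue by induction.

Next we estimate oscillating integrals. Given $q$, put $A=4qd+2q+D$. Choose a smooth function $\psi$ on $\R^d$, supported in $|x|\le1/20$, with integral $1$ and with vanishing moments of orders $1,\dots,A$. In a chart, let $h_\eta$ be the convolution of $h$ with $\eta^{-d}\psi(\cdot/\eta)$ in the variable $x$.

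\begin{lm}\label{osc}
Let $p=\kappa/6$, and let $u\ge0$ be supported in $U$, with $\|u\|_{L^1}\le1$ and $\|u\|_\infty\le e^{\kappa n/16}$. Let $I\subset[-1,1]^b$ be a cube and let $g$ be admissible, with $|g|\le0.9$ on $I$. For $0\le k\le n$, $\eta\le\Lambda^{-4k}$ and $h=L^nu$, put
$$
X=\int_I(h_{\eta/2}-h_\eta)(s,g(s))\,ds .
$$
Then $\E X^{2q}\le e^{o(n)}e^{-q\kappa k/16}$.
\end{lm}

\pf For these $p$ and $u$ we have $H_k\le e^{o(n)-\kappa k/16}$. Write $X=\int\Psi h\,dm$. The function $\Psi$ is not random, and $|\Psi|\le CT_{g,\eta}$. By Taylor's formula and the moment conditions,
\begin{equation}\label{moments}
\Big|\int\Psi\tilde h\,dm\Big|\le C\eta^A\|\tilde h\|_{C^A}\qquad\mbox{for all }\tilde h\in C^A .
\end{equation}
We have $X^{2q}=\int\prod_{i=1}^{2q}u(y^i)\Psi(y^i_n)\,dm(y^1)\cdots dm(y^{2q})$. Let $Y=(y^i_t)_{i\le2q,\,t<n}$. Take a smooth $\vartheta:\R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $\iota=(i,t)$ with $n-k\le t<n$, set
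$$
\Theta_\iota(Y)=\prod_{(i',t')\ne(i,t)}\vartheta\big(|y^i_t-y^{i'}_{t'}|/\delta\big).
$$
Order these indices in any way and insert into the integral the identity
\begin{equation}\label{split}
1=\prod_\iota(1-\Theta_\iota)+\sum_\iota\Gamma_\iota,\qquad \Gamma_\iota=\Theta_\iota\prod_{\iota'<\iota}(1-\Theta_{\iota'}).
\end{equation}

{\em The first term of} (\ref{split}). On its support, every $y^i_t$ with $t\ge n-k$ is within $2\delta$ of another point $y^{i'}_{t'}$. So for each $i$, at least $k/2$ of these times have a partner with $i'\le i$, or at least $k/2$ have a partner with $i'\ge i$. One of the two alternatives holds for at least $q$ values of $i$. By symmetry we may assume it is the first, and then $y^i\in E_k(O_i)$ for these $i$. Summing (\ref{many}) over the possible sets of $i$, we bound this term by $C_qH_0^qH_k^q$, as required.

{\em The term $\Gamma=\Gamma_{(i,t)}$.} Fix the initial points, and put $j=n-t-1<k$. Let $\Omega_Q$ be the event that $Q(y^i_t)=Q$ and that $Q$ misses $y^i_0,\dots,y^i_{t-1}$. As before, these events are disjoint, $\Omega_Q$ does not depend on $\omega_Q$, and one of them occurs if $\Gamma(Y)\ne0$.

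Define a configuration $\tilde Y(z)$ as follows. Iterate all the initial points by $f_Q$, but restart the $i$-th orbit from the point $z$ at time $t+1$. On $\Omega_Q$, with $z=f(y^i_t)$, we have
\begin{equation}\label{decouple}
\Gamma(Y)\prod_{i'}\Psi(y^{i'}_n)=\Gamma(\tilde Y(z))\,\Psi(f_Q^jz)\prod_{i'\ne i}\Psi(f_Q^ny^{i'}).
\end{equation}
Indeed, if $\Gamma$ is non-zero on either configuration, then $y^i_t$ is the only point of that configuration in $Q$. In that case the two configurations coincide.

The right side of (\ref{decouple}) depends on $\omega_Q$ only through $z$. Let $h_0$ be the density of $z$ given by $(*)$. The average over $\omega_Q$ of the first two factors is $\int\Psi\tilde h\,dm$, where
$$
\tilde h=\big(h_0\cdot\Gamma\circ\tilde Y\big)\circ f_Q^{-j}\cdot|\det Df_Q^{-j}| .
$$
The derivatives of $h_0$ and $\Gamma$ up to order $A$ are $e^{o(n)}$, because $n/\delta=e^{o(n)}$. The non-constant components of $\tilde Y\circ f_Q^{-j}$ are $f_Q^{-1},\dots,f_Q^{-j}$. Hence
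$$
\|\tilde h\|_{C^A}\le e^{o(n)}\Lambda^{(A+D)k}\le e^{o(n)}\eta^{-A/2}.
$$
The other factors in (\ref{decouple}) have product at most $C\eta^{-2qd}$. By (\ref{moments}), the average of (\ref{decouple}) has modulus at most
$$
e^{o(n)}\eta^{A/2-2qd}\le e^{o(n)}\eta^q\le e^{o(n)}e^{-q\kappa k}.
$$
We sum over the disjoint events $\Omega_Q$ and over the $2qk$ indices $\iota$, and integrate over the initial points. $\Box$

\subsection{From moments to all discs and all densities}\label{end}

Put $\lambda=e^{-\kappa n/(20D)}$. Let $\mathcal U_n$ be the set of the functions $\phi_{\lambda,Q}/\int\phi_{\lambda,Q}\,dm$ whose cells meet $\overline U_0$. For large $n$ there are at most $e^{\kappa n}$ of them, and they satisfy the assumptions of Lemma~\ref{osc}. Fix $B$ such that, for large $n$,
\begin{equation}\label{crude}
\|L^n\|_{C^1\to C^1}\le e^{Bn},\qquad \|L^nu\|_{C^1}\le e^{(B-\kappa)n}\quad\mbox{for }u\in\mathcal U_n\cup\{\chi\}.
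\end{equation}
Fix a small rational $\eps>0$, with $(b+1)\eps<\kappa/6$, and take $r\ge(B+1)/\eps$. The exponents $\theta$ and $c$ obtained below will not depend on $\eps$.
\medskip

{\em Step 1: a finite family of discs.} For $0\le k\le n$, let $\cI_k$ be a partition of $[-1,1]^b$ into equal cubes with side comparable to $l_k=e^{-\eps n-\kappa k/(64b)}$. For each chart and each $I\in\cI_k$, sort the admissible $g$ by their $(r-1)$-jet at the centre of $I$, rounded to precision $e^{-(B+1)n}$. Choose one {\em representative} in each non-empty class. By Taylor's formula, every admissible $g$ is within $e^{-Bn}$ on $I$ of its representative $g_I$. The total number of representatives is at most $e^{B'n}$, where $B'$ depends on $\eps$. Fix $q$ with $q\eps>B'+\kappa+1$.

Compare $h(s,g(s))$ with the average of $h(s,\cdot)$ over the points of $K_i$ within $e^{-Bn}$ of $g(s)$. For $h\ge0$ this gives
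\begin{equation}\label{net}
\|h\|_*\le Ce^{b\eps n}\max_T\int Th\,dm+Ce^{-Bn}\|h\|_{C^1},
\end{equation}
where $T$ runs over the tubes with $\eta=2e^{-Bn}$ around the representatives.
\medskip

{\em Step 2: the growth of $Z_n$.} Let $p_*=\max(0,\limsup\frac1n\log Z_n)$, which is finite. Changing level $n$ moves $f$ by $O(a_n/\delta_n)$ in $C^1$. It therefore changes $Z_\ell$ by at most $e^{C\ell}a_n/\delta_n=o(1)$. So if $f_\omega\in\cN$ and $p>p_*(\omega)$, then $\omega\in\cG_n(p)$ for all large $n$.

Apply (\ref{many}) with $u=\chi$ and all $k_i=0$, and use Chebyshev's inequality. The probability that $\cG_n(p)$ holds and that some tube in (\ref{net}) has
$$
\int T\,L^n\chi\,dm>e^{\eps n}e^{n(p-\kappa)^+/2}
$$
is at most $e^{(B'-q\eps)n+o(n)}$. Apply the Borel--Cantelli lemma for every rational $p>0$, then use (\ref{net}) and (\ref{Zstar}), and let $p\downarrow p_*$. Almost surely,
$$
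p_*\le(b+1)\eps+(p_*-\kappa)^+/2 .
$$
This is impossible if $p_*\ge\kappa$. Hence $p_*\le(b+1)\eps<\kappa/6$, and so $\omega\in\cG_n(\kappa/6)$ for all large $n$.
\medskip

{\em Step 3: almost sure bounds.} We may now take $p=\kappa/6$. The argument of Step 2 shows that, almost surely and for large $n$,
\begin{equation}\label{sup}
\|L^nu\|_*\le Ce^{(b+1)\eps n}\qquad\mbox{for all }u\in\mathcal U_n\cup\{\chi\}.
\end{equation}
Put $\eta_k=\Lambda^{-4k}$. By Lemma~\ref{osc} and the Borel--Cantelli lemma, almost surely and for large $n$, we also have $|X|\le e^{\eps n-\kappa k/32}$. This holds simultaneously for all $u\in\mathcal U_n$, $k\le n$, $I\in\cI_k$, all representatives with $|g_I|\le0.9$ on $I$, and all $\eta=2^{-j}\eta_k$ with $0\le j\le2Bn$.

Sum over $j$. By (\ref{crude}), the remainder of the telescoping sum is $O(e^{-\kappa n})$, and so is the error made in replacing a graph by its representative. Plaques satisfy $|g_\xi|\le0.85$. Thus, for $h=L^nu$, every plaque and every $I\in\cI_k$,
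\begin{equation}\label{high}
\Big|\int_I(h-h_{\eta_k})(s,g_\xi(s))\,ds\Big|\le e^{2\eps n-\kappa k/32}.
\end{equation}

{\em Step 4: the H\"older estimate.} For such an $h$, write the function $G_i$ of (\ref{Pi}) as
$$
G(\xi)=\int a(s,\xi)\,h(s,g_\xi(s))\,ds ,
$$
where $a$ is $\alpha$-H\"older. By (\ref{sup}), $|G|\le Ce^{(b+1)\eps n}$. Let $|\xi-\xi'|=e^{-t}\le1$ and $C_1=\max(2B,\,8(d+1)\log\Lambda)/\alpha$. If $t>C_1n$, then (\ref{crude}) gives $|G(\xi)-G(\xi')|\le Ce^{-\alpha t/2}$.

Otherwise put $k=\lfloor t/C_1\rfloor\le n$. On each $I\in\cI_k$, replace both $a(s,\xi)$ and $a(s,\xi')$ by the value of $a(\cdot,\xi)$ at the centre of $I$. By (\ref{sup}), the total error is at most $Ce^{(b+1)\eps n}(l_k^\alpha+e^{-\alpha t})$. Next replace $h$ by $h_{\eta_k}$. By (\ref{high}), the total error is at most
$$
Cl_k^{-b}e^{2\eps n-\kappa k/32}=Ce^{(b+2)\eps n-\kappa k/64}.
$$
Finally,
$$
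\int|h_{\eta_k}(s,g_\xi(s))-h_{\eta_k}(s,g_{\xi'}(s))|\,ds\le C\eta_k^{-d-1}e^{-\alpha t}\|h\|_{L^1}\le Ce^{-\alpha t/2}.
$$
The coordinate $\xi$ is a H\"older function of the point. So there is $\theta_1\in(0,\alpha^2]$, independent of $\eps$, such that
\begin{equation}\label{bump}
\|\Pi L^nu\|_{C^{\theta_1}}\le Ce^{(b+2)\eps n}\qquad\mbox{for all }u\in\mathcal U_n .
\end{equation}

{\em Step 5: arbitrary densities.} After applying a fixed power of $L$, we may assume that $u$ is supported in $U_0$. Choose a point $y_Q$ in each cell, and put
\begin{equation}\label{S}
S_\lambda u=\sum_Qu(y_Q)\,\phi_{\lambda,Q}.
\end{equation}
This is a linear combination of elements of $\mathcal U_n$. The moduli of its coefficients have sum at most $\|u\|_{L^1}+C\lambda\|u\|_{C^1}$. By (\ref{bump}),
$$
\|\Pi L^nS_\lambda u\|_{C^{\theta_1}}\le Ce^{(b+2)\eps n}\big(\|u\|_{L^1}+\lambda\|u\|_{C^1}\big).
$$
The remainder $v=u-S_\lambda u$ satisfies $|v|\le C\lambda\|u\|_{C^1}\chi$ and $\|v\|_{C^1}\le C\lambda^{-1}\|u\|_{C^1}$. For small $\eps$, (\ref{sup}) and (\ref{crude}) give
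$$
\|\Pi L^nv\|_\infty\le\lambda^{1/2}\|u\|_{C^1},\qquad \|\Pi L^nv\|_{C^{\theta_1}}\le Ce^{Bn}\lambda^{-1}\|u\|_{C^1}.
$$
By interpolation, $\|\Pi L^nv\|_{C^\theta}\le C\lambda^{1/4}\|u\|_{C^1}$ for some $\theta\in(0,\theta_1)$ independent of $\eps$. Since $\eps$ is arbitrarily small, (\ref{ly}) follows with $c=\kappa/(100D)$. $\Box$

\section{Proof of Theorem~\ref{main}}

Every attractor has an absorbing domain that is a finite union of sets from a fixed countable base. For each such union, the maps for which it is a pseudohyperbolic absorbing domain form an open subset of the separable space ${\rm Diff}^\infty(M)$. This subset is covered by countably many neighbourhoods $\cN$. So, by Theorem~\ref{LY}, it is enough to prove 1)--4) for one map $f\in\cN$ that satisfies (\ref{ly}). The rest of the argument is deterministic.

\subsection{A renewal equation}

Write $y\sim y'$ if the two points lie on one plaque. Let $\cH$ be the Banach algebra of Borel functions on $U$ with finite norm
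$$
\|\varphi\|_\cH=\sup|\varphi|+\sup_{t\ge0}\ \sup_{y\sim y'}\ \sigma^{-t}|\varphi(f^ty)-\varphi(f^ty')| .
$$
It contains $C^1(M)$, and $\|\varphi\circ f\|_\cH\le\|\varphi\|_\cH$. The adjoint of $\Pi$ is $\Pi^*\varphi=\sum_i\chi_i\bar\varphi_i$, where $\bar\varphi_i$ is the $\beta$-average of $\varphi$ over the plaques of the $i$-th chart. It preserves continuity. Moreover, for bounded $\varphi$ the function $\Pi^*\varphi$ is Lipschitz along leaves. We therefore have
\begin{equation}\label{dual}
\|\Pi^*\varphi\|_\cH\le C\sup|\varphi|,\qquad
\Big|\int\varphi\circ f^t\,(h-\Pi h)\,dm\Big|\le\sigma^t\|\varphi\|_\cH\|h\|_{L^1},
\end{equation}
the second inequality for $h$ supported in $U_0$.

\begin{lm}\label{renew}
There are $\tau\ge1$, $\gamma>0$ and a bilinear form $P$ of finite rank such that, for $F=f^\tau$, $u\in C^1_c(U)$ and $\varphi\in\cH$,
\begin{equation}\label{exp}
\int u\cdot\varphi\circ F^t\,dm=P(u,\varphi)+O\big(e^{-\gamma t}\|u\|_{C^1}\|\varphi\|_\cH\big).
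\end{equation}
\end{lm}

\pf Let $\mathcal X$ be the space of complex $C^\theta$ functions supported in $K$. Take a large $j_0$. Using (\ref{S}), put $\Delta_{j_0}=S_{e^{-j_0}}$ and $\Delta_j=S_{e^{-j}}-S_{e^{-j+1}}$ for $j>j_0$. These operators have finite rank and map $\mathcal X$ into $C^1_c(U)$. Also $u=\sum_j\Delta_ju$ uniformly, and
$$
\|\Delta_ju\|_\infty\le Ce^{-\theta j}\|u\|_{C^\theta},\qquad\|\Delta_ju\|_{C^1}\le Ce^j\|u\|_{C^\theta}.
$$
Let $n_j=C_2j$, where $C_2\ge2/c$ is an integer, and use (\ref{ly}) with $\eps=\theta/(2C_2)$. The operators $R_j=\Pi L^{n_j}\Delta_j$ on $\mathcal X$ have finite rank and norm at most $Ce^{-\theta j/2}$. Hence $R(z)=\sum_jz^{n_j}R_j$ is a holomorphic family of compact operators in $|z|<e^\eps$, with $R(0)=0$. By the analytic Fredholm theorem, $(I-R(z))^{-1}$ is meromorphic in this disc, with principal parts of finite rank.

For $|z|<1$ let $\mathcal C(z)=\sum_{t\ge0}z^tL^t$, viewed as an operator from $L^1(U)$ to $\cH^*$. Split the series for $\Delta_ju$ at time $n_j$. On $\mathcal X$ this gives $\mathcal C(z)=\mathcal D(z)+\mathcal C(z)R(z)$, where
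$$
\mathcal D(z)=\sum_j\Big(\sum_{t<n_j}z^tL^t\Delta_j+z^{n_j}\sum_{t\ge0}z^tL^t(I-\Pi)L^{n_j}\Delta_j\Big).
$$
The operator $L$ preserves the $L^1$-norm. Together with (\ref{dual}), this shows that $\mathcal D(z):\mathcal X\to\cH^*$ is holomorphic for $|z|<\min(e^\eps,\sigma^{-1})$. So $\mathcal C=\mathcal D(I-R)^{-1}$ extends meromorphically beyond the unit circle. Its poles on the circle are simple, because $\|\mathcal C(z)\|\le C/(1-|z|)$. Apply Cauchy's formula, and note that $L^{n_0}$ maps $C^1_c(U)$ into $\mathcal X$. We obtain
\begin{equation}\label{exp0}
\int u\cdot\varphi\circ f^t\,dm=\sum_{\zeta\in\Sigma}\zeta^tP_\zeta(u,\varphi)+O\big(e^{-\gamma t}\|u\|_{C^1}\|\varphi\|_\cH\big).
\end{equation}
Here $\Sigma$ is a finite subset of the unit circle, and the $P_\zeta$ are non-zero forms of finite rank on $C^1_c(U)\times\cH$.

It remains to show that every $\zeta\in\Sigma$ is a root of unity. Take $\varphi$ with $P_\zeta(\cdot,\varphi)\ne0$. The functions $\varphi_T=\frac1T\sum_{t<T}\zeta^{-t}\varphi\circ f^t$ converge weakly in $L^2(U)$ to a non-zero limit. By Mazur's lemma, there are convex combinations $\tilde\varphi_T$ of the $\varphi_{T'}$, $T'\ge T$, that converge to it almost everywhere. Put $\psi=\lim\tilde\varphi_T$ where the limit exists, and $\psi=0$ elsewhere.

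Both $\tilde\varphi_T\circ f-\zeta\tilde\varphi_T$ and the oscillation of $\tilde\varphi_T$ on plaques tend to zero uniformly. So $\psi\circ f=\zeta\psi$ everywhere, and $\psi$ is constant on plaques. Thus $\psi^j\in\cH$ for all $j\ge1$, and (\ref{exp0}) applied to $\psi^j$ gives $\zeta^j\in\Sigma$. Since $\Sigma$ is finite, $\zeta$ is a root of unity. Take for $\tau$ a common order of the elements of $\Sigma$, and put $P=\sum P_\zeta$. $\Box$

\subsection{Physical measures and mixing}

Let $\varphi\in C^1$ be real, and let $A_T$ be its Birkhoff averages under $F$. Put
$$
\Phi_{T,T'}=\sup_{T\le j,j'\le T'}|A_j-A_{j'}| .
$$
For finite $T'$ these functions are continuous, and their $\cH$-norms are at most $2\|\varphi\|_\cH$. Let $u\in C^1_c(U)$, $u\ge0$. By (\ref{exp}), $F^t_*(u\,dm)$ converges weakly to an $F$-invariant measure $\nu_u$. The function $\Phi=\limsup A_T-\liminf A_T$ is $F$-invariant and at most $\Phi_{T,\infty}$. By monotone convergence and (\ref{exp}),
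$$
\int u\,\Phi\,dm\le\lim_{T'\to\infty}\int u\cdot\Phi_{T,T'}\circ F^t\,dm\le\nu_u(\Phi_{T,\infty})+Ce^{-\gamma t}.
$$
The right side tends to zero as $t,T\to\infty$, by Birkhoff's theorem for $\nu_u$. Letting $\varphi$ run over a countable dense set, we conclude that the empirical measures of almost every $y\in U$ converge to a limit $\nu^y$.

The map $y\mapsto\nu^y$, together with its domain, is $F$-invariant and constant on plaques. So if $E$ is the preimage of a Borel set of measures, then ${\bf 1}_E\in\cH$ and $\int_Eu\,dm=P(u,{\bf 1}_E)$. The number of disjoint such sets of positive volume is therefore at most the rank of $P$. Hence $\nu^y$ takes, almost everywhere, finitely many values $\nu_i$, with basins $\cB_i$ of positive volume. Clearly $f$ permutes them. Passing to Ces\`aro means in (\ref{exp}), we find for continuous $\varphi\in\cH$ that
\begin{equation}\label{Pform}
P(u,{\bf 1}_{\cB_j}\varphi)=\nu_j(\varphi)\int_{\cB_j}u\,dm,\qquad P(u,\varphi)=\sum_j\nu_j(\varphi)\int_{\cB_j}u\,dm .
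\end{equation}
This proves the first estimate in 2).

By linear independence, there are real $u_i\in C^1_c(U)$ such that $\int_{\cB_j}u_i\,dm$ is $1$ for $j=i$ and $0$ otherwise. For $\varphi,\psi$ of unit $C^1$-norm, consider
$$
\mathcal J=\int u_i\cdot\varphi\circ F^{t'}\cdot\psi\circ F^{t'+t}\,dm .
$$
Apply (\ref{exp}) with the test function $\varphi\cdot\psi\circ F^t$, whose $\cH$-norm is bounded. This gives $\mathcal J=\nu_i(\varphi\cdot\psi\circ F^t)+O(e^{-\gamma t'})$. Now apply it with the density $u_i\cdot\varphi\circ F^{t'}$, and then with the test functions ${\bf 1}_{\cB_j}\varphi$. By (\ref{Pform}),
\begin{align*}
\mathcal J&=\sum_j\nu_j(\psi)\int u_i\cdot({\bf 1}_{\cB_j}\varphi)\circ F^{t'}dm+O(\Lambda^{\tau t'}e^{-\gamma t})\\
&=\nu_i(\varphi)\nu_i(\psi)+O(e^{-\gamma t'}+\Lambda^{\tau t'}e^{-\gamma t}).
\end{align*}
Taking $t'$ to be a small fixed fraction of $t$ proves the second estimate in 2), with a smaller $\gamma$. In particular, $\nu_i$ is ergodic for $F$, and $\bar\nu_i$ is ergodic for $f$.

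\subsection{Openness of basins and the SRB property}

By (\ref{dual}) and (\ref{exp0}), the function $v=\Pi(L^{t+\tau}-L^t)u$ has $L^1$-norm at most $Ce^{-\gamma t}\|u\|_{C^1}$. By (\ref{ly}), its $C^\theta$-norm is at most $C_\eps e^{\eps t}\|u\|_{C^1}$ for every $\eps>0$. Since
$$
\|v\|_\infty\le C\|v\|_{L^1}^{\theta/(\theta+D)}\|v\|_{C^\theta}^{D/(\theta+D)},
$$
the functions $\Pi L^tu$ converge uniformly and exponentially fast along each residue class of $t$ mod $\tau$. Taking $u=u_i$, we see that the measure $\Pi\nu_i$, defined by duality, has a continuous density $h_i$. For general $u$, (\ref{Pform}) shows that the limits are combinations of the $h_i$ with coefficients bounded by $\|u\|_{L^1}$. So, after decreasing $\gamma$,
\begin{equation}\label{smooth}
\|\Pi L^tu\|_\infty\le C\|u\|_{L^1}+Ce^{-\gamma t}\|u\|_{C^1}.
\end{equation}

The basin $\cB_i$ contains every plaque that it meets, and $\nu_i(\cB_i)=1$. Hence $h_i=0$ almost everywhere outside $\cB_i$. Consider the open set $\mathcal O_i=\{y\in U_0:\Pi^*h_i(y)>0\}$. It has full $\nu_i$-measure, because $\nu_i(\Pi^*{\bf 1}_{\{h_i>0\}})=1$. It lies in $\cB_i$ up to zero volume, because
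$$
\int_{U_0\setminus\cB_i}\Pi^*h_i\,dm=\int h_i\,\Pi{\bf 1}_{U_0\setminus\cB_i}\,dm=0 .
$$
Every point of $\cB_i$ visits $\mathcal O_i$. So $\cB_i$ is contained in the open set $U\cap\bigcup_{t\ge0}F^{-t}\mathcal O_i$ and has full volume in it. This proves 1).

For each distinct $\bar\nu_i$, take the largest open subset of $U$ that lies, up to zero volume, in its basin. These sets are disjoint and forward invariant, and each of them meets $\cA$. If $f|_\cA$ is transitive, there can be only one.

To prove 3), let $\chi^+$ be the sum of the positive exponents of $(F,\nu_i)$. It is positive by {\bf C}. For a positive function $\rho$ put
$$
D_n(y,\rho)=\{y':\ |F^ty'-F^ty|\le\rho(F^ty),\ 0\le t\le n\}.
$$
We use two standard facts about ergodic measures of $C^2$ diffeomorphisms, which come from Lyapunov charts and Ma\~n\'e's partition lemma; see \cite{Ma} and \cite[\S 2]{LYo}. First, for each $\eps>0$ there is a measurable $\rho>0$, with $\rho\circ F\ge e^{-\eps}\rho$, such that $m(D_n(y,\rho))\le C(y)e^{-n(\chi^+-\eps)}$ for $\nu_i$-almost every $y$. Second, there is a partition $\mathcal P$ of finite entropy such that, for $y$ in a set of positive measure and all $n$, the atom $\mathcal P_n(y)$ of $\bigvee_{t=0}^nF^{-t}\mathcal P$ lies in $D_n(y,\rho/2)$.

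Take $e^{-\eps}>\sigma$. Then there is $t_0=t_0(y)$ such that, for $t\ge t_0$, the $F^t$-image of any plaque has diameter less than $\rho(F^ty)/2$. So all plaques meeting $\mathcal P_n(y)$ lie in $\hat D_n=F^{-t_0}D_{n-t_0}(F^{t_0}y,\rho)$, and
$$
\nu_i(\mathcal P_n(y))\le\Pi\nu_i(\hat D_n)\le\|h_i\|_\infty\,m(\hat D_n)\le C'(y)\,e^{-n(\chi^+-\eps)} .
$$
By the Shannon--McMillan--Breiman theorem and Ruelle's inequality, the entropy of $\nu_i$ equals $\chi^+$. By the theorem of Ledrappier and Young \cite{LYo}, this equality implies absolute continuity on unstable manifolds. This proves 3).

\subsection{Stability}

We may assume that $\varphi\in C^1$. Put $\varphi_*=\max_i\bar\nu_i(\varphi)$. Take a smooth $\vartheta:\R\to[0,1]$ equal to $0$ below $\varphi_*+\eps$ and to $1$ above $\varphi_*+2\eps$, and let
$$
v_T=\chi\cdot\vartheta\Big(\frac1T\sum_{t<T}\varphi\circ f^t\Big).
$$
By 1), $\|v_T\|_{L^1}\to0$ as $T\to\infty$, while $\|v_T\|_{C^1}\le C\Lambda^T$. Fix an integer $l>\gamma^{-1}\log\Lambda$, and put $n=lT$. An admissible disc $W$ that lies in a strong stable leaf meets a bounded number of plaques. So $\int_Wh\le C\|\Pi h\|_\infty$ for continuous $h\ge0$ supported in $U_0$. By (\ref{smooth}), all such discs satisfy
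\begin{equation}\label{two}
\int_WL^n\chi\le C_0,\qquad\int_WL^nv_T\le\varsigma_T,
\end{equation}
where $C_0\ge1$ does not depend on $T$, and $0<\varsigma_T\to0$.

Lemma~\ref{discs} with $r=2$ holds, with the same proof and uniform constants, for compositions of maps $C^2$-close to $f$. The discs it gives for compositions of length at least $n_1$ have tangent spaces close to the bundle $E^{ss}$ of $f$, if $n_1$ is large and the neighbourhood of $f$ is small. By compactness and unique integrability, they are $C^1$-close to discs in the leaves of $f$. So, for fixed $T$, we can choose $n_1$ and the neighbourhood in such a way that (\ref{two}) holds, with doubled right sides, for these discs and for any composition of $n$ maps in place of $f^n$.

Let $y_t=\tilde f_t\circ\dots\circ\tilde f_1(y)$. Call a window $[jT,(j+1)T)$ {\em bad} if the average of $\varphi(y_t)$ over it exceeds $\varphi_*+3\eps$. Fix a residue class of $j$ mod $l$. Its windows after time $n_0$ start at times $t_0<t_1<\dots$, with step $n$. Let $S\subset\{0,\dots,J-1\}$, and let $E_S$ be the set of $y\in U$ for which the windows starting at $t_i$, $i\in S$, are bad.

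Push ${\bf 1}_{E_S}\,dm$ forward to time $t_J+n_1$, and integrate over the discs $x={\rm const}$. As in (\ref{chain}), this bounds $m(E_S)$ by a sum over chains of discs with $y_{t_i}\in V_i^\circ$. Given $V_{i+1}$, the sum of the weights $w(V_i)$ is at most $CC_0$, by (\ref{sumw}) and (\ref{two}). For $i\in S$ we have $v_T=1$ on all of $V_i$, provided $T$ is large and the neighbourhood is small. Indeed, the orbits of points of $V_i$ approach each other exponentially, and for $T$ steps they stay close to orbits of $f$. Using $v_T$ in place of $\chi$ in (\ref{sumw}), we then bound the sum by $C\varsigma_T$.

It follows that the points with more than $\eps J$ bad windows among these $J$ have volume at most ${\rm const}\cdot(2CC_0\varsigma_T^{\,\eps})^J$, where $C$ does not depend on $T$. Choose $T$ so that $2CC_0\varsigma_T^{\,\eps}<1$. By the Borel--Cantelli lemma, for almost every $y$ the bad windows have upper frequency at most $\eps$ in each residue class. So the upper limit in 4) is at most $\varphi_*+3\eps+2\eps\sup|\varphi|$. Since $\eps$ is arbitrary, Theorem~\ref{main} is proved. $\Box$
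\medskip

\noindent{\bf Proof of Corollary~\ref{fam}.} The maps (\ref{pert}) tend to $f_0$ as $n_*\to\infty$, and $C^\infty$ diffeomorphisms are $C^r$-dense. This gives the first statement. For a family, apply (\ref{pert}) to every $f_\mu$ with the same $\omega$. For fixed $n$ and $u$, the function $\Pi L^nu\in C^0(M)$ depends continuously on $f\in\cN\cap{\rm Diff}^\infty(M)$, so the conclusion of Theorem~\ref{LY} is a Borel condition on $f$. By Fubini's theorem, for almost every $\omega$ it holds for almost every $\mu$, in each of the countably many neighbourhoods $\cN$. $\Box$

\end{document}
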